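# Extendible cardinals do not make the Axiom of Choice forceable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Woodin's Axiom of Choice Conjecture asserts, in ZF, that if δ is extendible then collapsing $V_\delta$ to be countable forces the Axiom of Choice. We refute it, assuming only the consistency of ZFC with an extendible cardinal. Every countable transitive model of ZFC extends to a model of ZF in which its extendible cardinals remain extendible and no set forcing forces Choice. The construction also preserves Vopěnka's Principle. As an application, Usuba's minimum ground theorem fails in ZF even if symmetric grounds are allowed.

## 1. Introduction

A cardinal κ is *extendible* if for every ρ > κ there is an elementary $j:V_\rho\to V_{\rho'}$ with critical point κ and $j(\kappa)>\rho$.

Usuba [U1] proved in ZFC that an extendible cardinal puts the universe within one set forcing of a canonical inner model, its mantle. Goldberg [Go] showed that this forcing need not be smaller than the extendible cardinal. Without Choice there is a prior question: does an extendible cardinal put the universe within one set forcing of *any* model of ZFC? Woodin conjectured that it does.

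**Axiom of Choice Conjecture** ([W, Definition 231], [WDR, Definition 29]). *In ZF, if δ is extendible, then $\mathrm{Col}(\omega,V_\delta)$ forces the Axiom of Choice.*

Blass's principle SVC says that there is a set $S$ such that every set is the range of a partial function on $S\times\lambda$ for some ordinal λ. It holds if and only if some set forcing forces Choice [Bl, Theorem 4.6]. So the conjecture implies that an extendible cardinal yields SVC.

### Previous results

Woodin proved that the HOD Conjecture implies the Axiom of Choice Conjecture in $L(\mathcal P(\mathrm{Ord}))$, given an extendible cardinal [W, WDR]. He asked whether it implies the full conjecture (see [DGK]).

The strongest positive results I know are due to Duncan, Goldberg and Karagila [DGK]. Suppose that κ is supercompact. Then either all sufficiently large regular cardinals are ω-Jónsson, or $L(\mathcal P^\alpha(\mathrm{Ord}))\models\mathrm{SVC}$ for every α. Moreover, SVC holds outright if Łoś's theorem holds for κ-complete ultrafilters on ordinals.

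On the negative side, the Bristol model [Ka] was devised as a step towards a counterexample. It fails SVC but has no extendible cardinals. Hayut and Shani [HS] obtained similar failures of SVC over arbitrary ground models. To my knowledge, an extendible cardinal together with the failure of SVC had been obtained only from large cardinal axioms that contradict Choice.

### New results

**Theorem A.** *Let $V$ be a countable transitive model of ZFC. There is a transitive model $N\supseteq V$ of ZF, with the same ordinals, such that:*

1. *SVC fails in $N$. Thus no set forcing over $N$ forces Choice.*
2. *Every extendible cardinal of $V$ is extendible in $N$.*
3. *If $V$ satisfies Vopěnka's Principle, as a scheme, then so does $N$.*
4. *There is a cardinal χ of $V$, below every inaccessible of $V$, such that each set of ordinals in $N$ is a union of cells of a partition in $V$ with at most χ cells. In particular, cardinals and cofinalities above χ are preserved.*

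Each sentence verified in $N$ uses only finitely many axioms in $V$. The usual reflection argument therefore gives:

**Corollary B.** *If ZFC + "there is an extendible cardinal" is consistent, then ZF does not prove the Axiom of Choice Conjecture. Neither does ZF with a proper class of extendible cardinals, or with Vopěnka's Principle, provided that the same hypothesis is consistent with ZFC.*

The HOD Conjecture is a provability assertion, hence arithmetical, and $N$ has the same arithmetic as $V$. So if it is consistent with ZFC and an extendible cardinal, it does not imply the Axiom of Choice Conjecture. This answers Woodin's question.

Call $W$ a *ground* of a model if the model is a set-generic extension of $W$, and a *symmetric ground* if the model is a symmetric extension of $W$. Grounds need not be downward directed in ZF [U2], but symmetric grounds are downward directed under SVC [U3]. Extendible cardinals cannot replace SVC here.

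**Theorem C.** *There is a model $N^*$ satisfying the conclusions of Theorem A which has two grounds containing no common symmetric ground of $N^*$. In particular, $N^*$ has neither a minimum ground nor a minimum symmetric ground.*

### Method

We first build a model with a set of atoms. It has one level of points for each ordinal. A point of level β is a generic set of sequences of points from lower levels. Towers of this kind go back to Monro [Mo]; see also [Ka, Sh, HS]. In place of a permutation group we use a category of supports with amalgamation, as in the theory of atomic toposes and sheaf models [BD, Fo, BS].

The difficulty is to put the lifted elementary embeddings *inside* the model. For this we allow a support to contain a family of level-β points indexed by a set built from the lower levels. An embedding $j$ moves level β up to level $j(\beta)$, so its lift is a family of exactly this kind. Theorem 3.2 constructs a single support for the whole lift. It plays the role of Silver's master condition.

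## 2. The category of supports

In Sections 2 and 3 we work in ZFC. Composition of arrows is written $gf$ or $g\circ f$.

Call a set $E$ of ordinals *sparse* if, for each inaccessible λ, the limit ordinals in $E\cap\lambda$ are bounded below λ. There is no restriction on successor ordinals.

We define small categories $\mathcal C_\beta$ by recursion. Along with $\mathcal C_\beta$ we define a set-valued functor $X_\beta$ on it, and a subset $D_\beta(g)\subseteq X_\beta(e)$ for each arrow $g:c\to e$. Lemma 2.1 is verified along with the recursion.

**Layers.** Let $c\in\mathcal C_\beta$. A *β-layer over $c$* is a pair $(B,R)$ which assigns to each arrow $g:c\to e$ of $\mathcal C_\beta$:

- a set $B(g)\subseteq\omega$;
- for each $k:e\to e'$ in $\mathcal C_\beta$, an injection $B(g)\to B(kg)$, written $b\mapsto k\cdot b$, with $\mathrm{id}\cdot b=b$ and $l\cdot(k\cdot b)=(lk)\cdot b$;
- a relation $R(g)\subseteq B(g)\times D_\beta(g)$.

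We require *invariance*: for all $b\in B(g)$ and $x\in X_\beta(e)$,
$$(b,x)\in R(g)\iff(k\cdot b,kx)\in R(kg).$$
In constructions we allow arbitrary countable sets $B(g)$, and tacitly relabel them as subsets of ω.

**Embeddings.** Let $f:c\to d$ be in $\mathcal C_\beta$, and let $(B,R)$ and $(B',R')$ be layers over $c$ and $d$. An *embedding along $f$* is a family of injections $\varphi_g:B(gf)\to B'(g)$, indexed by the arrows $g$ of $\mathcal C_\beta$ with source $d$, such that:

- **(E1)** $k\cdot\varphi_g(b)=\varphi_{kg}(k\cdot b)$.
- **(E2)** If $y\in B'(g)$ and $k\cdot y\in\operatorname{ran}\varphi_{kg}$, then $y\in\operatorname{ran}\varphi_g$.
- **(E3)** For $x\in D_\beta(gf)$, we have $(b,x)\in R(gf)$ if and only if $(\varphi_g(b),x)\in R'(g)$.

If $\varphi'$ is a further embedding along $f'$, then $g\mapsto\varphi'_g\circ\varphi_{gf'}$ is an embedding along $f'f$. For (E3) this uses Lemma 2.1(a).

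**Objects and arrows.** An object of $\mathcal C_\alpha$ is a function $c$ on a sparse subset of α such that, for each $\beta\in\operatorname{dom}c$, we have $c{\restriction}\beta\in\mathcal C_\beta$ and $c(\beta)=(B^c_\beta,R^c_\beta)$ is a β-layer over $c{\restriction}\beta$. At all other levels we regard $c$ as having the empty layer.

An arrow $f:c\to d$ is a sequence whose β-th term is an embedding of the β-layer of $c$ into that of $d$, along the arrow $f{\restriction}\beta:c{\restriction}\beta\to d{\restriction}\beta$. We write its components as $f_{\beta,g}$. Composition is levelwise:
$$(kf)_{\beta,g}=k_{\beta,g}\circ f_{\beta,\,g\circ(k\restriction\beta)}.\tag{1}$$
In formulas concerning level β, we often write $k$ for $k{\restriction}\beta$.

**Points and threads.** Put $A_\beta(c)=B^c_\beta(\mathrm{id})$. For $f:c\to d$ and $a\in A_\beta(c)$, put
$$fa=f_{\beta,\mathrm{id}}(f\cdot a),\qquad I_\beta(f)=\operatorname{ran}f_{\beta,\mathrm{id}}\subseteq A_\beta(d).$$
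By (E1) and (1), $A_\beta$ is a functor, and its maps are injective.

For successor β let $K_\beta=\{\beta-1\}$. For limit β let $K_\beta$ be the set of successor ordinals below β. For β > 0 and $g:c\to e$, define
$$X_\beta(e)=\prod_{\delta\in K_\beta}A_\delta(e),$$
$$D_\beta(g)=\{x\in X_\beta(e): x(\delta)\in I_\delta(g)\text{ on a nonempty final segment of }K_\beta\}.$$
Arrows act on $X_\beta$ coordinatewise. Put $X_0(e)=D_0(g)=\varnothing$. Both $X_\beta$ and $D_\beta$ depend only on levels below β, so the recursion is legitimate.

Let $\mathcal C=\bigcup_\alpha\mathcal C_\alpha$. Each $\mathcal C_\alpha$ is a full subcategory, and the empty object is initial. There is a canonical arrow $d{\restriction}\alpha\to d$. Every arrow $h:c\to d$ with $c\in\mathcal C_\alpha$ is the composite of $h{\restriction}\alpha$ with this arrow.

**Lemma 2.1.** *Let $f:c\to d$, $g:d\to e$, $k:e\to e'$, $a\in A_\beta(e)$ and $x\in X_\beta(e)$.*

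*(a) $I_\beta(gf)\subseteq I_\beta(g)$ and $D_\beta(gf)\subseteq D_\beta(g)$. Also $D_\beta(\mathrm{id}_e)=X_\beta(e)$.*

*(b) $a\in I_\beta(g)\iff ka\in I_\beta(kg)$, and $x\in D_\beta(g)\iff kx\in D_\beta(kg)$.*

*(c) $(a,x)\in R^e_\beta(\mathrm{id})\iff(ka,kx)\in R^{e'}_\beta(\mathrm{id})$.*

*Proof.* Part (a) follows from (1). By (1) and injectivity, $ka\in I_\beta(kg)$ if and only if $k\cdot a\in\operatorname{ran}g_{\beta,k}$. By (E1) and (E2), this is equivalent to $a\in I_\beta(g)$. The assertion about $D_\beta$ follows coordinatewise. For (c), apply invariance and then (E3), noting that $kx\in D_\beta(k)$. ∎

**Lemma 2.2 (Amalgamation).** *Let $f_i:c\to d_i$, for $i=0,1$, be arrows of $\mathcal C_\eta$.*

*(a) There are $l_i:d_i\to e$ in $\mathcal C_\eta$ with $l_0f_0=l_1f_1$.*

*(b) Suppose that α < η and that arrows $k_i:d_i{\restriction}(\alpha+1)\to e^*$ of $\mathcal C_{\alpha+1}$ amalgamate the arrows $f_i{\restriction}(\alpha+1)$. Then we can also arrange that*
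$$l_i{\restriction}\alpha=k_i{\restriction}\alpha,\qquad I_\alpha(l_0)\cap I_\alpha(l_1)=I_\alpha(l_0f_0).$$

*Proof.* In (a), put α = 0. In (b), start with $e{\restriction}\alpha=e^*{\restriction}\alpha$ and $l_i{\restriction}\alpha=k_i{\restriction}\alpha$. From α on, the domain of $e$ will agree with $\operatorname{dom}d_0\cup\operatorname{dom}d_1$, so it is sparse. We construct the levels β ≥ α recursively, taking unions at limits. Write $h=l_0f_0=l_1f_1$ for the part already constructed.

For $g$ in $\mathcal C_\beta$ with source $e{\restriction}\beta$, identify $B^c_\beta(gh)$ with its image under $(f_i)_{\beta,gl_i}$, and write
$$B^{d_i}_\beta(gl_i)=B^c_\beta(gh)\sqcup E_i(g).$$
By (E1) and (E2), the maps $b\mapsto k\cdot b$ respect this decomposition. Define
$$B^e_\beta(g)=B^c_\beta(gh)\sqcup E_0(g)\sqcup E_1(g),\qquad R^e_\beta(g)=R^{d_0}_\beta(gl_0)\cup R^{d_1}_\beta(gl_1).$$
This is a layer. Let $(l_i)_{\beta,g}$ be the inclusions. They satisfy (E1) and (E2), and the square commutes. By (1), the construction ensures that
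$$I_\beta(gl_0)\cap I_\beta(gl_1)=I_\beta(gh)\tag{2}$$
for every γ > β and every $g$ with source $e{\restriction}\gamma$.

For (E3), we must show that $R^{d_0}_\beta(gl_0)$ and $R^{d_1}_\beta(gl_1)$ agree on $(b,x)$ whenever $b\in B^c_\beta(gh)$ and $x\in D_\beta(gl_0)\cap D_\beta(gl_1)$.

- If β = 0, there is no such $x$.
- If β = α in case (b), both relations agree with $R^{e^*}_\alpha(g)$ at the common image of $b$ under $k_0f_0=k_1f_1$.
- If β > α, a final segment of $K_\beta$ lies in $[\alpha,\beta)$. By (2) at those levels, $x\in D_\beta(gh)$. So both relations agree with $R^c_\beta(gh)$. ∎

**Lemma 2.3.** *If $kf=kf'$, then $f=f'$.*

*Proof.* Suppose inductively that $f{\restriction}\beta=f'{\restriction}\beta$. By (1), $f_{\beta,gk}=f'_{\beta,gk}$ for all $g$. Given an arbitrary index $g'$, amalgamate in $\mathcal C_\beta$ to get $lg'=gk$. By (E1), $l\cdot f_{\beta,g'}(b)=l\cdot f'_{\beta,g'}(b)$ for all $b$. The action of $l$ is injective, so $f_{\beta,g'}=f'_{\beta,g'}$. ∎

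**Lemma 2.4.**

*(a) If $c\in\mathcal C_\eta$ and $K\subseteq\eta$ is sparse, there is $f:c\to d$ in $\mathcal C_\eta$ with $A_\beta(d)\ne I_\beta(f)$ for all $\beta\in K$.*

*(b) If β > 0, $c\in\mathcal C_{\beta+1}$ and $a\neq a'$ are in $A_\beta(c)$, there are $f:c\to d$ and $x\in X_\beta(d)$ with $(fa,x)\in R^d_\beta(\mathrm{id})$ and $(fa',x)\notin R^d_\beta(\mathrm{id})$.*

*Proof.* (a) Recursively let $B^d_\beta(g)$ be $B^c_\beta(gf)$, with one new point added when $\beta\in K$. Transition maps send the new point to the new point. Let $R^d_\beta(g)=R^c_\beta(gf)$, and let $f_{\beta,g}$ be the inclusion.

(b) Apply (a) to $c{\restriction}\beta$ and $K_\beta$. This gives $f$ and $d$ below β, and some $x\in X_\beta(d)\setminus D_\beta(f)$. At level β put
$$B^d_\beta(g)=B^c_\beta(gf),\qquad R^d_\beta(g)=R^c_\beta(gf)\cup\{((gf)\cdot a,\ gx)\}.$$
Invariance holds because all transition maps are injective. The identity maps satisfy (E3) because $gx\notin D_\beta(gf)$. At $g=\mathrm{id}$, the only point related to $x$ is $fa$. ∎

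## 3. A support for an elementary embedding

Let η be a limit ordinal, and let $j:V_\eta\to V_{\eta'}$ be elementary with critical point κ and $j(\kappa)>\eta$. Let θ ≥ κ satisfy $\langle\mathcal C_\alpha:\alpha\le\theta\rangle\in V_\eta$.

The recursion of Section 2 is absolute to limit rank initial segments containing it, so $j(\mathcal C_\theta)=\mathcal C_{j(\theta)}$. Define a functor $J:\mathcal C\to\mathcal C_{j(\theta)}$ and a set Δ by
$$Jc=j(c{\restriction}\theta),\qquad Jf=j(f{\restriction}\theta),\qquad \Delta=\bigcup_{c\in\mathcal C_\theta}\operatorname{dom}j(c)\setminus\kappa.$$
Write $J^\gamma$ for $J$ followed by restriction to γ.

**Lemma 3.1.**

*(a) $J^\kappa c=c{\restriction}\kappa$, and likewise for arrows.*

*(b) For γ ≥ κ, $J^{\gamma+1}c=J^{\gamma+1}(c{\restriction}\gamma)$, and likewise for arrows.*

*(c) Δ is sparse and $\kappa\notin\Delta$.*

*Proof.* Part (a) holds because $\mathcal C_\beta\in V_\kappa$ for β < κ. Part (b) is trivial if γ ≥ θ. Otherwise $J(c{\restriction}\gamma)=(Jc){\restriction}j(\gamma)$, and $j(\gamma)\ge j(\kappa)>\gamma$.

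For (c), the limit ordinals in $\operatorname{dom}c\cap\kappa$ are bounded below κ. Hence $\operatorname{dom}j(c)$ has no limit ordinal in $[\kappa,j(\kappa))$. This gives $\kappa\notin\Delta$, and sparseness at inaccessibles $\lambda\le j(\kappa)$. If $\lambda>j(\kappa)$ is inaccessible, then $|\mathcal C_\theta|<\lambda$, so the limit ordinals in $\Delta\cap\lambda$ form a union of fewer than λ bounded sets. ∎

By (b), level γ of $Jc$ depends only on levels of $c$ strictly below γ. This is what makes the next recursion possible.

**Theorem 3.2.** *There is an object $m\in\mathcal C_{j(\theta)}$, and for each $g:m\to e$ in $\mathcal C_{j(\theta)}$ an arrow $\varepsilon_g:Je\to e$, such that $\varepsilon_g{\restriction}\kappa$ is the identity and*
$$k\circ\varepsilon_g=\varepsilon_{kg}\circ Jk$$
*for every $k:e\to e'$ in $\mathcal C_{j(\theta)}$.*

*Proof.* By recursion on $\gamma\in[\kappa,j(\theta)]$ we define $m{\restriction}\gamma$, with domain $\Delta\cap\gamma$, and arrows $\varepsilon^\gamma_g:J^\gamma e\to e$ for all $g:m{\restriction}\gamma\to e$ in $\mathcal C_\gamma$. We maintain:

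- (i) $\varepsilon^\gamma_g{\restriction}\beta=\varepsilon^\beta_{g\restriction\beta}$ for κ ≤ β < γ.
- (ii) $k\varepsilon^\gamma_g=\varepsilon^\gamma_{kg}\circ J^\gamma k$ for $k:e\to e'$ in $\mathcal C_\gamma$.
- (iii) $I_\beta(\varepsilon^\gamma_g)\subseteq I_\beta(g)$ for κ ≤ β < γ.

At γ = κ take identity arrows, using Lemma 3.1(a). At limits take unions. If $\gamma\notin\Delta$, every $Je$ is empty at level γ, and we pass to γ + 1 using empty maps.

Now let $\gamma\in\Delta$, and write $\varepsilon_g$ for $\varepsilon^\gamma_g$. Below,
$$g:m{\restriction}\gamma\to e,\qquad k:e\to e',\qquad l:e'\to e''$$
range over arrows of $\mathcal C_\gamma$. Since $\kappa\notin\Delta$, we have γ > κ, so a final segment of $K_\gamma$ lies in $[\kappa,\gamma)$. Thus (ii), Lemma 2.1(a) and (iii) give
$$D_\gamma(k\varepsilon_g)\subseteq D_\gamma(\varepsilon_{kg})\subseteq D_\gamma(kg).\tag{3}$$

*Step 1: the sets of the new layer.* Define
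$$B(g)=B^{Je}_\gamma(\varepsilon_g),\qquad \psi_{g,k}=(Jk)_{\gamma,\varepsilon_{kg}}.$$
By (ii), $\psi_{g,k}$ is an injection from $B^{Je}_\gamma(k\varepsilon_g)$ to $B(kg)$. The map $\psi_{g,\mathrm{id}}$ is the identity. By (1) and (ii),
$$\psi_{g,lk}=\psi_{kg,l}\circ(Jk)_{\gamma,\,l\varepsilon_{kg}}.\tag{4}$$
Define transition maps $B(g)\to B(kg)$ by
$$k*b=\psi_{g,k}(k\cdot b),$$
where the dot is the action in the γ-layer of $Je$. By (E1) for $Jk$ and (4), every $b\in B^{Je}_\gamma(k\varepsilon_g)$ satisfies
$$l*\psi_{g,k}(b)=\psi_{kg,l}\big((Jk)_{\gamma,\,l\varepsilon_{kg}}(l\cdot b)\big)=\psi_{g,lk}(l\cdot b).\tag{5}$$
It follows that $l*(k*b)=(lk)*b$ for $b\in B(g)$. Equation (5) also says that, for fixed $g$, the family $k\mapsto\psi_{g,k}$ satisfies (E1).

This family satisfies (E2) as well. Suppose that $y\in B(kg)$ and $l*y\in\operatorname{ran}\psi_{g,lk}$. By (4) and injectivity, $l\cdot y\in\operatorname{ran}(Jk)_{\gamma,l\varepsilon_{kg}}$. By (E2) for $Jk$, we get $y\in\operatorname{ran}\psi_{g,k}$.

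*Step 2: the relation.* Put $R_0(g)=R^{Je}_\gamma(\varepsilon_g)$, a subset of $B(g)\times D_\gamma(\varepsilon_g)$. For $x\in D_\gamma(k\varepsilon_g)$, condition (E3) for $Jk$ says
$$(b,x)\in R^{Je}_\gamma(k\varepsilon_g)\iff(\psi_{g,k}(b),x)\in R_0(kg).\tag{6}$$
Combining this with invariance in $Je$, we get, for $x\in D_\gamma(\varepsilon_g)$,
$$(b,x)\in R_0(g)\iff(k*b,kx)\in R_0(kg).\tag{7}$$
In particular, membership in $R_0$ persists along all arrows. Define
$$R(g)=\{(b,x)\in B(g)\times X_\gamma(e):\ (k*b,kx)\in R_0(kg)\text{ for some }k\}.$$
By (3) and Lemma 2.1(b), $R(g)\subseteq B(g)\times D_\gamma(g)$.

The relation $R$ is invariant. Clearly $(k*b,kx)\in R(kg)$ implies $(b,x)\in R(g)$. For the converse, amalgamate $k$ with an arrow witnessing $(b,x)\in R(g)$, and use persistence. So $(B,R)$ is a layer, and we set $m(\gamma)=(B,R)$.

By (7), $R(g)$ agrees with $R_0(g)$ on $B(g)\times D_\gamma(\varepsilon_g)$. By (3), therefore, (6) remains true with $R$ in place of $R_0$.

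*Step 3: the arrows.* Let $\bar g:m{\restriction}(\gamma+1)\to\bar e$ be in $\mathcal C_{\gamma+1}$, with restriction $g:m{\restriction}\gamma\to e$. By Lemma 3.1(b), $J^{\gamma+1}\bar e=J^{\gamma+1}e$. Extend $\varepsilon_g$ to $\varepsilon_{\bar g}=\varepsilon^{\gamma+1}_{\bar g}$ by
$$(\varepsilon_{\bar g})_{\gamma,k}=\bar g_{\gamma,k}\circ\psi_{g,k}:\quad B^{Je}_\gamma(k\varepsilon_g)\to B(kg)\to B^{\bar e}_\gamma(k).$$
Both factors satisfy (E1) and (E2), so the composite does. Condition (E3) follows from (6) for $R$, the inclusions (3), and (E3) for $\bar g$. Thus $\varepsilon_{\bar g}$ is an arrow. Clauses (i) and (iii) are immediate.

For (ii), let $\bar k:\bar e\to\bar e'$ be in $\mathcal C_{\gamma+1}$, with restriction $k$. Only level γ needs checking. By (1), (4) and Lemma 3.1(b),
$$
\begin{aligned}
(\bar k\varepsilon_{\bar g})_{\gamma,l}
&=\bar k_{\gamma,l}\circ\bar g_{\gamma,lk}\circ\psi_{g,lk}\\
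&=(\bar k\bar g)_{\gamma,l}\circ\psi_{kg,l}\circ(Jk)_{\gamma,\,l\varepsilon_{kg}}\\
&=(\varepsilon_{\bar k\bar g}\circ J^{\gamma+1}\bar k)_{\gamma,l}.
\end{aligned}
$$
This completes the recursion. ∎

## 4. A model with atoms

From now on $V$ is a countable transitive model of ZFC, $\mathcal C$ is computed in $V$, and ordinals are those of $V$. We work in an ambient universe with infinitely many atoms, which can be simulated in ZFC. ZFA denotes ZF with a set of atoms.

### Realizations

Externally, $\mathcal C$ is countable. Choose a chain $c_0\to c_1\to\cdots$ in $\mathcal C$ with the following property. For all $h:c\to c_n$ and $f:c\to d$, there is $n'>n$ such that the composite $c\to c_n\to c_{n'}$ factors through $f$. Such a chain exists by bookkeeping and Lemma 2.2(a).

The *realizations* of $c$ are the elements of
$$F(c)=\varinjlim_n\operatorname{Hom}(c,c_n).$$
For $t\in F(d)$ and $f:c\to d$, composition gives $tf\in F(c)$. Write $t{\restriction}\alpha$ for the composite of $t$ with the canonical arrow $d{\restriction}\alpha\to d$.

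Let $\mathbf A_\beta=\varinjlim A_\beta(c_n)$ and $\mathbf X_\beta=\varinjlim X_\beta(c_n)$. Each $t\in F(d)$ induces injections $a\mapsto ta$ of $A_\beta(d)$ into $\mathbf A_\beta$ and $x\mapsto tx$ of $X_\beta(d)$ into $\mathbf X_\beta$. By Lemma 2.1(c), the relations $R^d_\beta(\mathrm{id})$ induce a relation $\mathbf R_\beta\subseteq\mathbf A_\beta\times\mathbf X_\beta$, which these injections preserve and reflect. We identify the countably infinite set $\mathbf A_0$ with a set of atoms.

**Lemma 4.1.**

- **(F1)** *Finitely many realizations $s_i\in F(d_i)$ can be written as $s_i=th_i$ for a single $t\in F(e)$. If every $d_i$ is in $\mathcal C_\alpha$, we can take $e\in\mathcal C_\alpha$.*
- **(F2)** *If $th=th'$, then $h=h'$.*
- **(F3)** *For $s\in F(c)$ and $f:c\to d$, there is $t\in F(d)$ with $tf=s$. In particular, every $F(d)$ is nonempty.*
- **(F4)** *Suppose in addition that $r\in F(d{\restriction}(\alpha+1))$ and $r\circ(f{\restriction}(\alpha+1))=s{\restriction}(\alpha+1)$. Then we can choose $t$ in (F3) with $t{\restriction}\alpha=r{\restriction}\alpha$.*
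- **(F5)** *If $t\in F(d)$, $f:c\to d$ and $a\in A_\alpha(d)\setminus I_\alpha(f)$, there is $t'\in F(d)$ with $t'f=tf$, $t'{\restriction}\alpha=t{\restriction}\alpha$ and $t'a\ne ta$.*

*Proof.* For (F1), pass to a late $c_n$ and restrict to α. Property (F2) follows from Lemma 2.3. Property (F3) follows from the choice of the chain and the existence of an initial object.

For (F4), use (F1) to find $t_1\in F(d')$, $f':c\to d'$ and $k:d{\restriction}(\alpha+1)\to d'{\restriction}(\alpha+1)$ with $s=t_1f'$ and $r=(t_1{\restriction}(\alpha+1))k$. By (F2), $k$ and the identity amalgamate the restrictions of $f$ and $f'$. Lemma 2.2(b) gives $lf=l'f'$ with $l{\restriction}\alpha=k{\restriction}\alpha$ and $l'{\restriction}\alpha=\mathrm{id}$. Choose $t_2$ with $t_2l'=t_1$, and take $t=t_2l$.

For (F5), apply Lemma 2.2(b) with $f_0=f_1=f$ and $k_0=k_1=\mathrm{id}$. If $l_0a=l_1a$, this point lies in $I_\alpha(l_0)\cap I_\alpha(l_1)=I_\alpha(l_0f)$, contrary to Lemma 2.1(b). Choose $t_2$ with $t_2l_0=t$, and take $t'=t_2l_1$. ∎

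### Names

In $V$ we define increasing sets $\mathrm{Nm}_\xi$ of names, taking unions at limits. Each name is *over* an object. A *ξ-term at $d$* is a pair $u=(h,\sigma)$, where $\sigma\in\mathrm{Nm}_\xi$ is over some $c$ and $h:c\to d$. For $k:d\to e$, put $ku=(kh,\sigma)$. There are two kinds of names, tagged to keep them distinct.

- $\mathrm{Nm}_0$ consists of the *atom names* $(c,a)$ over $c$, where $c\in\mathcal C_1$ and $a\in A_0(c)$.
- $\mathrm{Nm}_{\xi+1}$ adds all *set names* $(c,T)$ over $c$. Here $c\in\mathcal C_{\xi+2}$, and $T$ is a set of *entries* $(f,u)$, where $f:c\to d$ is in $\mathcal C_{\xi+2}$ and $u$ is a ξ-term at $d$.

Names and terms are evaluated at realizations of their objects:
$$(c,a)^s=sa,\qquad (c,T)^s=\{u^t:(f,u)\in T,\ tf=s\},\qquad (h,\sigma)^t=\sigma^{th}.$$
Thus $(ku)^t=u^{tk}$. Names in $\mathrm{Nm}_\xi$ involve only $\mathcal C_{\xi+1}$. So a ξ-term $u$ at $d$ restricts to a term $u{\restriction}\alpha$ at $d{\restriction}\alpha$ for every α > ξ, and $u^t$ depends only on $t{\restriction}(\xi+1)$.

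Let $M_\xi$ be the set of all values of names in $\mathrm{Nm}_\xi$, and let $M=\bigcup_\xi M_\xi$. We have $M_0=\mathbf A_0$, and every set in $M_{\xi+1}$ is a subset of $M_\xi$. So all these sets are transitive.

If $U\in V$ is a set of terms at $d$, the name with entries $(\mathrm{id},u)$, for $u\in U$, has value $\{u^t:u\in U\}$ at $t$. This gives canonical terms for pairs and sequences of terms. It also gives names $\check x\in\mathrm{Nm}_\xi$ over the empty object for all $x\in V_\xi$. Hence $V\subseteq M$. Every ordinal in $M_\xi$ is below ξ, so $M$ and $V$ have the same ordinals.

The next lemma says that truth does not depend on the realization.

**Lemma 4.2 (Truth).**

*(a) There is a relation $\Vdash_\xi$ in $V$, defined uniformly by set recursion, with the following property. For all formulas φ, objects $d\in\mathcal C_{\xi+1}$, ξ-terms $\vec u$ at $d$, and $t\in F(d)$,*
$$d\Vdash_\xi\varphi(\vec u)\iff M_\xi\models\varphi(\vec u^{\,t}).$$

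*(b) For each formula φ there is a relation $d\Vdash\varphi(\vec u)$, definable in $V$, with the same property for $M$ and arbitrary objects and terms.*

*Proof.* In (a), all arrows range over $\mathcal C_{\xi+1}$ and all terms are ξ-terms. Let $v=(h,(c,T))$ be a term at $e$ with a set name. Its *listed members* are the terms $lu$ such that $(f,u)\in T$ and $lf=h$. By (F1) and (F2), for such a term $v$ at $d$ and $t\in F(d)$,
$$v^t=\{w^{t'}:\ k:d\to e,\ t'k=t,\ w\text{ a listed member of }kv\}.\tag{8}$$
Terms with atom names have no listed members. Define:

- $d\Vdash_\xi$ "$u$ is an atom" if $u$ has an atom name.
- $d\Vdash_\xi u\in v$ if there are $k:d\to e$ and a listed member $w$ of $kv$ with $e\Vdash_\xi ku=w$.
- $d\Vdash_\xi u=v$ in two cases. In the first, both have atom names and determine the same point of $A_0(d)$. In the second, both have set names, and for every $k:d\to e$ and every listed member $w$ of $ku$ we have $e\Vdash_\xi w\in kv$, and symmetrically.
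- Boolean connectives are interpreted classically.
- $d\Vdash_\xi\exists y\,\varphi(y,\vec u)$ if there are $k:d\to e$ and a term $w$ at $e$ with $e\Vdash_\xi\varphi(w,k\vec u)$.

The atomic clauses are a recursion on the natural sum of the stages at which the two names appear. The equivalence in (a) follows by the same induction, using (8). Here (F3) ensures that every arrow $k$ in a clause is realized over the given $t$. For the existential clause, one direction uses (F3) and the other uses (F1).

For (b), use $\Vdash_\xi$ with ξ large enough for atomic formulas. In the existential clause, allow arbitrary arrows and terms. The same argument applies. ∎

**Lemma 4.3.** *Every subset of $M_\xi$ definable over $M$ with parameters belongs to $M_{\xi+1}$.*

*Proof.* Let $Y=\{y\in M_\xi:M\models\varphi(y,\vec v^{\,s})\}$, where $s\in F(c)$. Let τ be the name over $c{\restriction}(\xi+2)$ with the entries
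$$(f{\restriction}(\xi+2),\ u{\restriction}(\xi+2)),$$
for all $f:c\to d$ in $\mathcal C$ and all ξ-terms $u$ at $d$ such that $d\Vdash\varphi(u,f\vec v)$. These entries form a set by Separation in $V$, and $\tau\in\mathrm{Nm}_{\xi+1}$. We claim that its value at $s{\restriction}(\xi+2)$ is $Y$.

By (F1) and Lemma 4.2, that value includes $Y$. Conversely, suppose that $y$ arises from a displayed entry and a realization $r\in F(d{\restriction}(\xi+2))$. By (F4), there is $t\in F(d)$ with $tf=s$ and $t{\restriction}(\xi+1)=r{\restriction}(\xi+1)$. Then $y=u^t$, and Lemma 4.2 gives $y\in Y$. ∎

**Proposition 4.4.** *$M$ satisfies ZFA, the sets $M_\xi$ form its rank hierarchy over the atoms, and its pure part is $V$.*

*Proof.* Extensionality, Foundation and Infinity are clear. Lemma 4.3 gives Separation, Pairing, Union and the set of atoms. It also gives
$$M_{\xi+1}=\mathbf A_0\cup(\mathcal P(M_\xi)\cap M)\in M,$$
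and hence Power Set and the description of the rank hierarchy.

For Collection, suppose that $M\models\forall y\in z\,\exists y'\,\varphi(y,y',\vec v^{\,s})$, where $s\in F(c)$. Choose ξ with $z\subseteq M_\xi$ and $c\in\mathcal C_{\xi+1}$. Consider the pairs $(f,u)$ where $f:c\to d$ is in $\mathcal C_{\xi+1}$, $u$ is a ξ-term at $d$, and $d\Vdash\exists y'\varphi(u,y',f\vec v)$. They form a set in $V$. By Collection in $V$, there is ζ such that each has a witnessing ζ-term at some extension of $d$. By (F1) and (F3), every $y\in z$ has a witness in $M_\zeta$.

Finally, if $v^s\subseteq V_\rho$ with $s\in F(c)$, then $v^s=\{x\in V_\rho:c\Vdash\check x\in v\}\in V$. By induction on rank, every pure set of $M$ is in $V$. ∎

## 5. SVC fails in $M$

We represent the points of each level by sets. Let $\operatorname{code}(\mathbf a)=\mathbf a$ for $\mathbf a\in\mathbf A_0$. For β > 0, $\mathbf x\in\mathbf X_\beta$ and $\mathbf a\in\mathbf A_\beta$, put
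$$\operatorname{code}(\mathbf x)=\langle\operatorname{code}(\mathbf x(\delta)):\delta\in K_\beta\rangle,\qquad
\operatorname{code}(\mathbf a)=\{\operatorname{code}(\mathbf x):(\mathbf a,\mathbf x)\in\mathbf R_\beta\}.$$

**Lemma 5.1.** *The coding is injective on each $\mathbf A_\beta$, and its range $Z_\beta$ belongs to $M$. For each $a\in A_\beta(d)$ there is a term $[a]$ at $d$ such that $[a]^t=\operatorname{code}(ta)$ for all $t\in F(d)$.*

*Proof.* We use induction on β, defining the terms by recursion in $V$. At level 0 use atom names.

Let β > 0. Distinct elements of $\mathbf X_\beta$ come from a common $X_\beta(c_n)$ and differ in some coordinate. So they have distinct codes. By Lemma 2.4(b) and (F3), distinct elements of $\mathbf A_\beta$ are distinguished by their relation to some element of $\mathbf X_\beta$. This proves injectivity.

For $x\in X_\beta(e)$, let $[x]$ be the canonical term for the sequence of terms $[x(\delta)]$. Let $[a]$ be given by the name over $d{\restriction}(\beta+1)$ with the entries $(f,[x])$, where $f:d{\restriction}(\beta+1)\to e$ is in $\mathcal C_{\beta+1}$ and $(fa,x)\in R^e_\beta(\mathrm{id})$. By (F1), it has the required values.

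Finally, $Z_\beta$ is the value of the name over the empty object with the entries $(\varnothing\to d,[a])$, for $d\in\mathcal C_{\beta+1}$ and $a\in A_\beta(d)$. ∎

**Proposition 5.2.** *In $M$, no partial function on $M_\xi\times\lambda$, for an ordinal λ, has range $Z_{\xi+1}$. Hence SVC fails in $M$.*

*Proof.* Put α = ξ + 1. Suppose that $\pi=v^s$ is such a function, where $s\in F(c)$. By Lemma 2.4(a) and (F3), choose $f:c\to d$, $a\in A_\alpha(d)\setminus I_\alpha(f)$ and $t\in F(d)$ with $tf=s$.

Write $\operatorname{code}(ta)=\pi(y,\nu)$. By (F1) we may extend $d$ and $t$ so that $y=u^t$ for a ξ-term $u$. Lemma 2.1(b) keeps $a$ outside $I_\alpha(f)$. Now
$$d\Vdash (fv)(u,\check\nu)=[a].$$
Take $t'$ from (F5). Then $(fv)^{t'}=\pi$ and $u^{t'}=y$. So $\pi(y,\nu)=\operatorname{code}(t'a)\neq\operatorname{code}(ta)$, a contradiction. ∎

*Remark.* The same argument shows that, for inaccessible κ, no function in $M$ chooses a member of $Z_\beta$ for unboundedly many limit β < κ. Thus the sparseness condition used in Theorem 3.2 also produces the kind of failure of Łoś's theorem that [DGK] shows to be necessary.

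## 6. Lifting embeddings into $M$

**Proposition 6.1.** *For every limit ξ there is a limit η > ξ with the following property. Suppose that $j:V_\eta\to V_{\eta'}$ is an elementary embedding in $V$, with critical point κ < ξ and $j(\kappa)>\eta$. Then $M$ contains an elementary embedding $\hat\jmath:M_\xi\to M_{j(\xi)}$ which fixes every atom and extends $j{\restriction}V_\xi$.*

*Proof.* Put θ = ξ + 1. Choose η so that $V_\eta$ contains the recursions defining $\mathcal C_\theta$, $\mathrm{Nm}_\xi$ and $\Vdash_\xi$. By absoluteness to limit rank initial segments, $j$ sends these to $\mathcal C_{j(\theta)}$, $\mathrm{Nm}_{j(\xi)}$ and $\Vdash_{j(\xi)}$.

Apply Theorem 3.2 in $V$, and fix $r\in F(m)$. Let $\hat\jmath$ be the set of all pairs
$$\big(u^{t\restriction\theta},\ j(u)^{t\varepsilon_g}\big),\tag{9}$$
where $g:m\to e$ is in $\mathcal C_{j(\theta)}$, $t\in F(e)$ satisfies $tg=r$, and $u$ is a ξ-term at $e{\restriction}\theta$. Note that $j(u)$ is a $j(\xi)$-term at $Je$.

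*The set $\hat\jmath$ belongs to $M$.* Consider the name over $m$ with one entry $(g,w)$ for each such $g$ and $u$. Here $w$ is the canonical term at $e$ for the ordered pair of $u$ and $\varepsilon_g\,j(u)$. This name belongs to $V$, and its value at $r$ is $\hat\jmath$.

*Finitely many pairs have a common representation.* Suppose that $t=t'k$, with $k$ in $\mathcal C_{j(\theta)}$. Replacing $(g,t,u)$ by $(kg,t',(k{\restriction}\theta)u)$ leaves the first coordinate of (9) unchanged. By Theorem 3.2, it also leaves the second unchanged:
$$j\big((k{\restriction}\theta)u\big)^{t'\varepsilon_{kg}}=j(u)^{t'\varepsilon_{kg}Jk}=j(u)^{t'k\varepsilon_g}=j(u)^{t\varepsilon_g}.$$
So by (F1) and (F2), finitely many pairs in $\hat\jmath$ can be represented using the same $g$ and $t$. Also by (F1), every element of $M_\xi$ occurs as a first coordinate.

*Elementarity.* For a common representation, Lemma 4.2 and the elementarity of $j$ give
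$$
\begin{aligned}
M_\xi\models\varphi(\vec u^{\,t\restriction\theta})
&\iff e{\restriction}\theta\Vdash_\xi\varphi(\vec u)\\
&\iff Je\Vdash_{j(\xi)}\varphi(j(\vec u))\\
&\iff M_{j(\xi)}\models\varphi(j(\vec u)^{t\varepsilon_g}).
\end{aligned}
$$
Taking φ to be equality shows that $\hat\jmath$ is a function. The general case shows that it is elementary.

Atoms are fixed because $j$ fixes atom names and arrows of $\mathcal C_1$, and $\varepsilon_g{\restriction}1$ is the identity. Finally, $j(\check x)$ is the check name of $j(x)$, so $\hat\jmath$ extends $j{\restriction}V_\xi$. ∎

## 7. Removing the atoms

Forcing over ZFA works as it does over ZF, with each atom serving as its own name (see [BS, Hal]). The extension satisfies ZFA, with the same atoms and ordinals, and its pure part satisfies ZF.

Let $\mathbb P_0\in M$ be the set of finite injective sequences of atoms, ordered by extension. Let $\mathbb P$ be either $\mathbb P_0$ or $\mathbb P_0\times\mathbb P_0$. Let $G\subseteq\mathbb P$ be $M$-generic, and let **$N$ be the pure part of $M[G]$**.

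In $M$, define $U_0=\varnothing$ and $U_{\rho+1}=\mathcal P(\mathbb P\times U_\rho)$, taking unions at limits. By induction,
$$V^N_\rho=\{\sigma^G:\sigma\in U_\rho\}.$$
The forcing relation for satisfaction in $V^N_\rho$ is defined from $\mathbb P$ and $U_\rho$ by the usual set recursion.

### Proof of Theorem A

**(1)** Suppose that $S\subseteq V^N_\rho$ witnesses SVC in $N$. The set of atoms is countable in $M[G]$. Recursively replacing atoms by tagged integers, and sets by tagged sets, shows that every set in $M[G]$ is in bijection there with a pure set.

Thus each set $Z\in M$ is, in $M[G]$, the range of a partial function π on some $S\times\lambda$. Take a name $\dot\pi$ and a condition $p_0\in G$ forcing that it is a function. In $M$, send $(p,\sigma,\nu)$ to $z\in Z$ when
$$p\le p_0\quad\text{and}\quad p\Vdash\dot\pi(\sigma,\check\nu)=\check z.$$
This is a partial surjection from $(\mathbb P\times U_\rho)\times\lambda$ onto $Z$. So $\mathbb P\times U_\rho$ witnesses SVC in $M$, contradicting Proposition 5.2.

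**(2)** Let κ be extendible in $V$, and let ρ > κ. Choose a limit ξ > ρ such that $M_\xi$ contains the recursions defining $U_\rho$ and the forcing relation for $V^N_\rho$. Take η from Proposition 6.1, take $j$ on $V_\eta$ from the extendibility of κ, and obtain $\hat\jmath\in M$.

The embedding $\hat\jmath$ fixes $\mathbb P$ and each of its conditions. It sends $U_\rho$ and its forcing relation to $U_{j(\rho)}$ and its forcing relation. Therefore
$$j^*(\sigma^G)=\hat\jmath(\sigma)^G\qquad(\sigma\in U_\rho)$$
is a well-defined elementary embedding $j^*:V^N_\rho\to V^N_{j(\rho)}$. It is a pure set of $M[G]$, so it belongs to $N$. It agrees with $j$ on ordinals, so its critical point is κ and $j^*(\kappa)>\rho$.

**(3)** We use the following consequence of Vopěnka's Principle in ZFC ([SRK]; see [Ham] for the scheme). For every definable class $E$ of ordinals there are arbitrarily large κ such that, for all η > κ, there is an elementary
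$$j:(V_\eta,\in,E\cap\eta)\to(V_{\eta'},\in,E\cap\eta')$$
with critical point κ and $j(\kappa)>\eta$.

Suppose that $\varphi(x,z)$ defines in $N$ a proper class $\mathcal K$ of structures in a common language. Let $E$ be the class of limit ρ such that $\mathbb P$ forces φ to be absolute between $V^N_\rho$ and $N$. This class is unbounded by reflection in $M$. It is definable in $V$ by Lemma 4.2(b), applied to the empty object.

Choose κ as above so that $z$ and the language lie in $V^N_\kappa$. Choose $\mathfrak A\in\mathcal K$ of rank at least κ, and $\rho\in E$ above its rank. Construct $j^*$ as in (2) from an embedding $j$ that preserves $E$.

Then $j(\rho)\in E$, and $j^*$ fixes $V^N_\kappa$ pointwise, by induction on rank. Hence $j^*(\mathfrak A)\in\mathcal K$. This structure has rank greater than ρ, so it differs from $\mathfrak A$. The restriction of $j^*$ is an elementary embedding of $\mathfrak A$ into it.

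**(4)** Let $\chi=|\mathrm{Nm}_{\omega+1}|^V$, which is below every inaccessible of $V$. Let $Y\subseteq\lambda$ belong to $N$, with $\mathbb P$-name $\dot Y=v^s$, where $s\in F(c)$. For ν < λ, put
$$P_\nu=\{p\in\mathbb P:p\Vdash\check\nu\in\dot Y\}\subseteq M_\omega.$$
The proof of Lemma 4.3 gives a sequence $\langle\tau_\nu:\nu<\lambda\rangle\in V$ of names in $\mathrm{Nm}_{\omega+1}$ such that $\tau_\nu$ has value $P_\nu$ at $s{\restriction}(\omega+2)$. So $Y$ is a union of fibres of the map $\nu\mapsto\tau_\nu$.

Apply this, through a pairing function, to the graph of a function $\pi\in N$ between ordinals. The cells contained in the graph are partial functions. The union of all cells that are partial functions belongs to $V$, includes π, and allows at most χ values at each argument. Hence cardinals and cofinalities above χ are preserved. ∎

### Proof of Theorem C

Take $\mathbb P=\mathbb P_0\times\mathbb P_0$ and $G=G_0\times G_1$. Let $N^*$ be the pure part of $M[G]$, and let $N_i$ be the pure part of $M[G_i]$. The proof of Theorem A applies to $N^*$.

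In $M[G_i]$, the generic enumeration of the atoms identifies $\mathbb P_0$ with the poset of finite injective sequences of integers. The hierarchy $U_\rho$ for that poset consists of pure sets. Hence $N^*$ is a Cohen extension of each $N_i$.

By mutual genericity, a subset of $V_\rho$ lying in both $M[G_0]$ and $M[G_1]$ lies in $M$. By Proposition 4.4, it lies in $V$. Induction on rank gives $N_0\cap N_1=V$.

Suppose that $W\subseteq N_0\cap N_1$ is a symmetric ground of $N^*$. Then $N^*=W(x)$ for some set $x$ [U3, Lemma 3.1]. Since $W\subseteq V$, every set of $N^*$ lies in some $L(V_\alpha\cup\operatorname{trcl}\{x\})$. Each rank initial segment $V_\alpha$ of $V$ is well-orderable in $N^*$. So $(\operatorname{trcl}\{x\})^{<\omega}$ witnesses SVC in $N^*$, contradicting Theorem A(1). ∎

## References

- [BD] M. Barr and R. Diaconescu, *Atomic toposes*, J. Pure Appl. Algebra 17 (1980).
- [Bl] A. Blass, *Injectivity, projectivity, and the axiom of choice*, Trans. Amer. Math. Soc. 255 (1979).
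- [BS] A. Blass and A. Scedrov, *Freyd's models for the independence of the axiom of choice*, Mem. Amer. Math. Soc. 79 (1989).
- [DGK] H. Duncan, G. Goldberg and A. Karagila, *Large cardinals, small violations of choice*, arXiv:2611.05140.
- [Fo] M. Fourman, *Sheaf models for set theory*, J. Pure Appl. Algebra 19 (1980).
- [Go] G. Goldberg, *Usuba's extendible cardinal*, arXiv:2108.06903.
- [Hal] E. Hall, *A characterization of permutation models in terms of forcing*, Notre Dame J. Formal Logic 43 (2002).
- [Ham] J. D. Hamkins, *The Vopěnka principle is inequivalent to but conservative over the Vopěnka scheme*, arXiv:1606.03778.
- [HS] Y. Hayut and A. Shani, *Intermediate models with deep failure of choice*, preprint, 2024.
- [Ka] A. Karagila, *The Bristol model: an abyss called a Cohen real*, arXiv:1704.06939.
- [Mo] G. P. Monro, *Models of ZF with the same sets of sets of ordinals*, Fund. Math. 80 (1973).
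- [Sh] A. Shani, *Borel reducibility and symmetric models*, arXiv:1810.06722.
- [SRK] R. Solovay, W. Reinhardt and A. Kanamori, *Strong axioms of infinity and elementary embeddings*, Ann. Math. Logic 13 (1978).
- [U1] T. Usuba, *Extendible cardinals and the mantle*, arXiv:1803.03944.
- [U2] T. Usuba, *Choiceless Löwenheim–Skolem property and uniform definability of grounds*, arXiv:1904.00895.
- [U3] T. Usuba, *Geology of symmetric grounds*, arXiv:1912.10246.
- [W] W. H. Woodin, *Suitable extender models I*, J. Math. Log. 10 (2010).
- [WDR] W. H. Woodin, J. Davis and D. Rodríguez, *The HOD Dichotomy*, arXiv:1605.00613.
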